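\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title{Free boundary regularity for almost minimizers without a maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study almost minimizers $u:\Omega\subset\R^n\to\R^m$ of
\[
J(u)=\int_\Omega W(x,D^ku)+q^2(x)\chi_{\{u\neq0\}},
\]
where $W$ is any positive definite quadratic form. In general there is no comparison principle, and no monotonicity formula is known. For all $n$, $m$ and $k$ we prove that flat free boundaries are $C^{1,\beta}$. For linear elasticity and for the bi-Laplacian we also prove, with no flatness assumption, that almost every free boundary point for harmonic measure is regular or two-phase. This applies to plates of least buckling load in every dimension.
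\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $m,k\ge1$ be integers. For a ball $B\Subset\Omega$ and $u\in H^k_\loc(\Omega;\R^m)$ set
\begin{equation}\label{J}
J_B(u)=\int_B W(x,D^ku)+q^2(x)\chi_{\{u\neq0\}}.
\end{equation}
Here $W(x,\cdot)$ is a quadratic form with $\Lambda^{-1}|\xi|^2\le W(x,\xi)\le\Lambda|\xi|^2$, and $\Lambda^{-1}\le q\le\Lambda$. Both $W$ and $q$ are H\"older continuous in $x$ with exponent $\alpha\in(0,1]$. We call $u$ an \emph{almost minimizer} if there is $\kappa\geq 0$ such that
\begin{equation}\label{am}
J_B(u)\le J_B(v)+\kappa r^\alpha\int_B\big(1+|D^ku|^2\big)
\end{equation}
for all balls $B\Subset\Omega$ of radius $r\le1$ and all $v\in u+H^k_0(B)$. The condition $J_B(u)\le(1+\kappa r^\alpha)J_B(v)$ of David and Toro \cite{DT} implies \eqref{am} with a larger $\kappa$.

Two examples are worth keeping in mind. Adding a null Lagrangian to $W$ does not affect \eqref{am}, and both examples become positive definite in this way.
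\begin{itemize}
\item[(L)] \emph{Linear elasticity}: $k=1$, $m=n$, and the energy density is $2\mu|\nabla^{\rm sym}u|^2+\lambda(\dv u)^2$, where $\mu_0=\min(\mu,\lambda+2\mu)>0$. It is equivalent to
\[
\mu_0|\nabla u|^2+(\mu-\mu_0)|\curl u|^2+(\lambda+2\mu-\mu_0)(\dv u)^2 .
\]
\item[(B)] \emph{Plates}: $k=2$, $m=1$, and the density is $(\Delta u)^2$, which is equivalent to $|D^2u|^2$.
\end{itemize}

For $k=m=1$ and $W=|\xi|^2$, Alt and Caffarelli \cite{AC} showed that flat free boundaries of minimizers are $C^{1,\beta}$; see also \cite{De}. Almost minimizers were shown to be Lipschitz in \cite{DT}, where the regularity of their free boundary was left open. That question was answered by David, Engelstein and Toro \cite{DET}, and then by De Silva and Savin \cite{DS}. The theorem of \cite{AC} has been extended to scalar quasilinear energies (see \cite{DNY} and its references) and to vector-valued maps with the Dirichlet energy \cite{CSY,KL,MTV}. In each of these settings the components of a minimizer solve scalar second order equations, and the proofs rely on barriers, Harnack inequalities or the subharmonicity of $|u|$.

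None of these tools exists for coupled systems or for $k\ge2$. The optimal regularity of the minimizer itself was obtained only recently, by De Philippis, Hirsch and Nahon \cite{DHN}. For the free boundary, the closest result we know concerns (B) in the plane. There Lamboley and Nahon \cite{LN} describe the boundary near points of density less than one, using the two-dimensional monotonicity formula of \cite{DKV} and an epiperimetric inequality. Global minimizers for (B) are studied in \cite{GM}. We know of no regularity theorem for the free boundary of (B) when $n\ge3$, or of (L) with $\lambda+\mu\ne0$ in any dimension.

\medskip
We need some notation. Almost minimizers are continuous, and we set
\[
Z(u)=\{u=0\},\qquad U(u)=\operatorname{int}(\supp u),\qquad \Gamma(u)=\Omega\cap\p U(u).
\]
The \emph{free boundary} $\Gamma$ is also the boundary of $\operatorname{int}Z$ in $\Omega$, so nodal sets inside the support are not counted. A point of $\Gamma$ is \emph{regular} if, near that point,
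\begin{itemize}
\item $U$ is the region on one side of a $C^{1,\beta}$ graph, where $\beta=\alpha/4$;
\item $D^ku|_U$ extends to a $C^{0,\beta}$ function on $\overline U$, with $W(y,D^ku(y))=q^2(y)$ on $\Gamma$.
\end{itemize}
The other points of $\Gamma$ are \emph{singular}.

Our main result, Theorem \ref{main}, holds for all $n$, $m$, $k$ and $W$. It says that if $u$ is close to a half-space solution in a small ball, then all free boundary points near the center are regular. It follows that a point is regular exactly when $U$ has a half-space as a weak tangent there (Theorem \ref{tangent}).

We then show that flat points do occur. For (L) and (B), the singular points that are not two-phase points have zero harmonic measure (Theorem \ref{harm}). If $k=1$ and $W$ is close to the Dirichlet integrand, regular points are dense in $\Gamma$, and we bound the dimension of the singular points at which $Z$ has a definite density (Theorem \ref{near}).

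The proof of Theorem \ref{main} uses only competitors, as in \cite{DT}. Its outline is the excess decay method of De Giorgi and Almgren \cite{Al}, with a gluing argument in a thin shell of the kind used by Luckhaus \cite{Lu}. The difficulty is specific to \eqref{J}. If the excess is $\e^2$, the free boundary moves by about $\e$. Interpolating linearly between two functions then costs a volume of order $\e$, which is far too much, and we cannot truncate instead. We therefore split $u$ into a deformed half-space solution and a remainder, in such a way that the two supports differ by a volume $O(\e^2)$. The deformation and the remainder are then cut off separately.

Section 2 contains the basic estimates. In Section 3 we construct the splitting, and in Section 4 we use it to prove strong convergence to a linear problem. Section 5 contains the regularity theorems. Section 6 deals with (L) and (B), Section 7 with systems near the Laplacian, and Section 8 with the buckling problem.

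\section{Almost minimizers are $C^{k-1,1}$ and nondegenerate}

Unless we say otherwise, constants depend only on $n,m,k,\Lambda,\alpha$. We write $B_r=B(0,r)$ and $u_{x,r}(y)=r^{-k}u(x+ry)$.

Let $W$ be a constant quadratic form with $\Lambda^{-3}|\xi|^2\le W(\xi)\le\Lambda^3|\xi|^2$, and set $J^W_B(u)=\int_BW(D^ku)+\chi_{\{u\ne0\}}$. We call $u$ a \emph{$\sigma$-minimizer} for $W$ in an open set if
\begin{equation}\label{sm}
J^W_B(u)\le J^W_B(v)+\sigma\int_B\big(1+|D^ku|^2\big)
\end{equation}
for all balls $B$ in that set and all $v\in u+H^k_0(B)$. When $\sigma=0$ we call $u$ a minimizer. The property is preserved by $u\mapsto u_{x,r}$.

An almost minimizer is a $\sigma$-minimizer in $B(x,r)\Subset\Omega$, $r\le 1$, for
\begin{equation}\label{freeze}
W_x=q(x)^{-2}W(x,\cdot),\qquad \sigma=C_*r^\alpha .
\end{equation}
Here $C_*$ also depends on $\kappa$ and the H\"older constants. Indeed, in \eqref{sm} we only need to consider $v$ with $J^{W_x}_B(v)\le J_B^{W_x}(u)$, and for these the error made by freezing the coefficients has the required size.

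We shall use the quantities
\[
M(x,r)=\fint_{B(x,r)}D^ku,\qquad z(x,r)=\frac{|Z\cap B(x,r)|}{|B(x,r)|},
\]
\[
\osc(x,r)=\Big(\fint_{B(x,r)}|D^ku-M(x,r)|^2\Big)^{1/2}.
\]
For minimizers, the optimal regularity below is due to \cite{DHN}. We include a short proof in the form that we need.

\begin{theorem}\label{lip}
Almost minimizers are locally $C^{k-1,1}$. In addition, there is $\sigma_0>0$ such that $\sigma_0$-minimizers in $B_1$ are locally $C^{k-1,1/2}$, with bounds that depend only on their $H^k$ norm.
\end{theorem}

\begin{proof}
Let $u$ be a $\sigma$-minimizer in $B=B(x,r)$, and let $w$ minimize $\int_BW(D^kw)$ in $u+H^k_0(B)$. By orthogonality and \eqref{sm},
\[
\int_BW(D^ku-D^kw)\le|Z\cap B|+\sigma\int_B(1+|D^ku|^2).
\]
The function $w$ solves an elliptic system with constant coefficients. Its interior estimates give, for $\theta\le1/2$,
\begin{equation}\label{osc}
\osc(x,\theta r)\le C\theta\osc+\,C\theta^{-n/2}\Big[z^{1/2}+\sigma^{1/2}(1+|M|+\osc)\Big],
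\end{equation}
with the right-hand side evaluated at $(x,r)$. Fix $\theta$ with $C\theta\le1/4$. Then
\[
|M(x,\theta r)-M|\le C_0\osc,\qquad C_0=\theta^{-n/2}.
\]
Since $D^ku=0$ almost everywhere on $Z$, we also have $z^{1/2}|M|\le\osc$.

Set $Y(r)=1+|M|+4C_0\osc$, and let $L$ be a large constant. If $|M|\ge L$, then \eqref{osc} gives $\osc(x,\theta r)\le\frac12\osc+C\sigma^{1/2}Y(r)$. Hence $Y(\theta r)\le(1+C\sigma^{1/2})Y(r)$. If $|M|<L$ and $\sigma$ is small, then $\osc(x,\theta r)\le\frac38\osc+C$. Hence $Y(\theta r)\le\frac58Y(r)+C$. In both cases
\[
Y(\theta r)\le\max\big\{(1+C\sigma^{1/2})Y(r),\,C\big\}.
\]
For $\sigma_0$ small this gives $Y(\theta^jr)\le C\theta^{-j/2}Y(r)$, and Morrey's lemma yields the second statement. For an almost minimizer we may use $\sigma=C_*(\theta^jr)^\alpha$ at step $j$. The resulting product converges, so $D^ku$ is locally bounded.
\end{proof}

Notice that $u$ and its derivatives of order less than $k$ vanish on $\Gamma$, since they vanish on $\operatorname{int}Z$.

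\begin{lemma}\label{nondeg}
There is $\delta_0>0$ such that, if $\sigma_0$ is small enough, a $\sigma_0$-minimizer in $B(x,r)$ with $\fint_{B(x,r)}\big(|D^ku|^2+\chi_{\{u\ne0\}}\big)\le\delta_0$ vanishes on $B(x,r/2)$.
\end{lemma}

\begin{proof}
Suppose that the average over $B_1$ is at most $\delta\le1/2$. Each $D^ju$ vanishes almost everywhere on $Z$, so the Sobolev--Poincar\'e and H\"older inequalities give $\int_{B_1}|D^ju|^2\le C\delta^{1+1/n}$ for $j<k$.

Cut $B_1\setminus B_{1/2}$ into $N$ shells of equal width, and choose one on which the integral of $|D^ku|^2+\chi_{\{u\ne0\}}$ is at most $C\delta/N$. Compare $u$ with $(1-\zeta)u$, where $\zeta$ goes from $1$ to $0$ across this shell. This gives
\[
\fint_{B_{1/2}}\big(|D^ku|^2+\chi_{\{u\ne0\}}\big)\le C\delta/N+C_N\delta^{1+1/n}+C\sigma_0\le\delta,
\]
if we choose $N$, then $\delta$, then $\sigma_0$.

Take $\delta_0=2^{-n}\delta$ and iterate at each point of $B(x,r/2)$. None of these points is a density point of $\{u\ne0\}$, and the lemma follows.
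\end{proof}

By Lemma \ref{nondeg} and Lebesgue's theorem, almost every point of $Z$ is interior to $Z$. Hence
\begin{equation}\label{null}
|\Gamma|=0\qquad\text{and}\qquad\chi_U=\chi_{\{u\neq0\}}\ \text{ almost everywhere.}
\end{equation}
In particular, a minimizer for $W$ solves the linear Euler--Lagrange system in $U$, and is real analytic there.

\begin{lemma}\label{compact}
Let $u_j$ be $\sigma_j$-minimizers for $W_j$ in a ball, bounded in $H^k$, with $\sigma_j\to0$ and $W_j\to W$. Then a subsequence converges in $C^{k-1}_\loc$ and $H^k_\loc$ to a minimizer $u$ for $W$, and $\chi_{U(u_j)}\to\chi_{U(u)}$ in $L^1_\loc$. On each compact subset of $\operatorname{int}Z(u)$ we have $u_j=0$ for $j$ large.
\end{lemma}

\begin{proof}
By Theorem \ref{lip} we may assume that $u_j\to u$ in $C^{k-1}_\loc$ and weakly in $H^k$. We may also assume that $(1+|D^ku_j|^2)dx$ converges weakly to a measure $\mu$.

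Let $B$ be a relatively compact ball with $\mu(\p B)=0$, and let $v=u$ outside $B$. Take a cutoff $\zeta$ equal to $1$ on $B$ and supported in a slightly larger ball $B'$. Comparing $u_j$ with $\zeta v+(1-\zeta)u_j$ gives
\[
\limsup J^{W_j}_B(u_j)\le J^W_B(v)+C\mu(\overline{B'}\setminus B).
\]
Let $B'$ decrease to $B$. Both terms of $J$ are lower semicontinuous, so $u$ is a minimizer. The choice $v=u$ shows that both terms converge, which gives the strong convergences. The last statement follows from Lemma \ref{nondeg}.
\end{proof}

If $u$ is an almost minimizer and $x\in\Gamma$, the limits of sequences $u_{x,r_j}$ with $r_j\to0$ are the \emph{blow-up limits} at $x$. They are minimizers for $W_x$ in $\R^n$, with bounded derivatives of order $k$.

\section{Flat free boundaries are close to graphs}

A \emph{half-space solution} for $W$ is a function
\[
P(x)=\frac{a}{k!}(x\cdot\nu)_+^k,\qquad a\in\R^m,\quad|\nu|=1,
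\]
such that $A=a\otimes\nu^{\otimes k}$ satisfies $W(A)=1$. We say that $u$ is \emph{$\eta$-flat} in $B(x,r)$, with respect to $P$, if $\|u_{x,r}-P\|_{H^k(B_1)}\le\eta$. The \emph{excess density} of $u$ is
\[
e=\chi_U\,W(D^ku-A).
\]

Let $\langle\cdot,\cdot\rangle$ be the scalar product defined by $W$. If $v=0$ almost everywhere outside a set $T$, then
\[
W(D^kv)+\chi_T=\chi_TW(D^kv-A)+2\langle A,D^kv\rangle .
\]
The last term is a null Lagrangian. So if $u$ is a $\sigma$-minimizer and such a $v$ lies in $u+H^k_0(B)$, then
\begin{equation}\label{exc}
\int_Be\le\int_{B\cap T}W(D^kv-A)+\sigma\int_B(1+|D^ku|^2).
\end{equation}

In this section and the next we take $\nu=e_n$ and write $x=(x',x_n)$. Balls of $\R^{n-1}$ are denoted by $B'$. Set
\[
F=|a|^{-2}\,a\cdot\p_n^{k-1}u .
\]
Then $\{F\ne0\}\subset U$, and $|\nabla F-e_n|^2\le Ce$ in $U$.

By Lemma \ref{compact}, for each $\tau>0$ there is $\eta>0$ such that an $\eta$-minimizer which is $\eta$-flat in $B_1$ satisfies
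\begin{equation}\label{strip}
u=0\ \text{ on }B_{3/4}\cap\{x_n\le-\tau\},\qquad|F-(x_n)_+|\le\tau\ \text{ on }B_{3/4}.
\end{equation}
In particular $\Gamma\cap B_{3/4}\subset\{|x_n|\le\tau\}$. Let $\eta_0$ be the constant that corresponds to $\tau=1/100$.

\begin{lemma}\label{improve}
For each $\eta>0$ there is $\delta>0$ with the following property. If $u$ is a $\delta$-minimizer which is $\eta_0$-flat in $B_1$, and $\fint_{B_1}e\le\delta^2$, then
\[
\|u-P(\cdot-ce_n)\|_{H^k(B_{1/2})}\le\eta
\]
for some $c$ with $|c|\le1/100$. If $0\in\Gamma$ we can take $c=0$.
\end{lemma}

\begin{proof}
Consider a sequence with $\delta\to0$. By Lemma \ref{compact}, its limit satisfies $D^ku=\chi_UA$, as well as \eqref{strip} with $\tau=1/100$. The horizontal derivatives of $D^{k-1}u$ vanish, so $\chi_U$ is a function $\chi(x_n)$.

Since $u=0$ in the lower part of $B_{3/4}$, we get $u=a\psi(x_n)$ in $B_{3/4}$, where $\psi^{(k)}=\chi$ and $\psi=0$ for $x_n\le-\tau$. Let $c=\inf\supp\chi$. Then $\psi>0$ for $x_n>c$, so $\chi=1$ there. Thus $u=P(\cdot-ce_n)$, and $|c|\le\tau$ by \eqref{strip}.

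If $c>0$, the terms of the sequence eventually vanish near $0$. If $c<0$, they eventually satisfy $F(0)>0$. So $c=0$ when $0$ lies on their free boundaries.
\end{proof}

Next we describe the deformed half-space solutions. Let $Q=B'_4\times(0,4)$. For $G\in C^\infty(Q)$ set
\[
N[G]=\sum_{i=1}^kx_n^{i-1}|D^iG|.
\]
Suppose that $|G|<1$ and $N[G]\le\delta_*$, where $\delta_*$ is a small constant. Then $\Psi_G(x)=x+G(x)e_n$ is bi-Lipschitz. Define, in $B_3$,
\[
D_G=\{x_n>G(x',0)\},\qquad P_G=P\circ\Psi_G^{-1}\ \text{ on }D_G,\qquad P_G=0\ \text{ elsewhere.}
\]
We claim that
\begin{equation}\label{model}
P_G\in C^{k-1,1}\qquad\text{and}\qquad|D^kP_G-A|\le C\,N[G]\circ\Psi_G^{-1}\ \text{ on }D_G.
\end{equation}
Indeed $P_G=a\rho^k/k!$, where $\rho+G(x',\rho)=x_n$. Dilate so that $\rho=1$ at a given point. The $k$-jet of $\Psi_G^{-1}$ there is a smooth function of that of $\Psi_G$. Hence
\[
|\nabla\rho-e_n|+\sum_{i=2}^k\rho^{i-1}|D^i\rho|\le CN[G]\circ\Psi_G^{-1}.
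\]
This gives the estimate in \eqref{model}. It also shows that the derivatives of $P_G$ of order less than $k$ are $O(\rho)$, so the extension by zero is $C^{k-1,1}$.

The point of the next proposition is that the volume in \eqref{graph} is controlled by the excess, and not by its square root.

\begin{proposition}\label{approx}
Let $\delta_1\in(0,\delta_*)$. Let $u$ be a $\sigma$-minimizer in $B_{100}$, and set $E=\int_{B_{100}}e$. If $\gamma=\sigma+E+\|u-P\|_{H^k(B_{100})}$ is small enough, there is $G\in C^\infty(Q)$ such that $N[G]\le\delta_1$ and
\begin{equation}\label{graph}
\int_QN[G]^2+\big|(U\triangle D_G)\cap B_3\big|+\|u-P_G\|^2_{H^k(B_3)}\le CE,
\end{equation}
where $C$ may depend on $\delta_1$. Moreover $\sup|G|\to0$ as $\gamma\to0$, and $|D^iG|\le C_{i,K}E^{1/2}$ on each compact set $K\subset Q$, for all $i\ge1$.
\end{proposition}

\begin{proof}
We locate the free boundary at each scale by looking at $F$ in a ball that stays away from it. Let $\phi$ be a radial mollifier supported in $B_1$, and set
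\[
\Theta(y,t)=\int F(y+2te_n+t\xi)\phi(\xi)\,d\xi-2t,\qquad B^*(y,t)=B(y+2te_n,t).
\]
For the function $P(\cdot-ce_n)$ we would have $\Theta=y_n-c$ whenever $|y_n-c|<t$.

If $u$ is $\eta_0$-flat in $B(y,8t)$, then by \eqref{strip}
\begin{equation}\label{two}
B^*(y,t)\subset U\qquad\text{and}\qquad y-2te_n\notin U.
\end{equation}
Differentiating under the integral sign, we then get
\begin{equation}\label{theta}
|\nabla_y\Theta-e_n|+|\p_t\Theta|\le C\Big(\fint_{B^*(y,t)}e\Big)^{1/2}.
\end{equation}
Let $\delta$ be a small constant, to be chosen soon. Call $(y,t)$ \emph{good} if
\[
\Theta(y,t)=0,\qquad u\text{ is $\eta_0$-flat in }B(y,8t),\qquad\fint_{B(y,8t)}e\le\delta^2 .
\]

\medskip\noindent\emph{Step 1: a stopping time.}
Let $x'\in B'_8$. For $\gamma$ small and $t\in[1,6]$, the equation $\Theta((x',H),t)=0$ has a unique small solution $H=H(x',t)$. With $y(t)=(x',H(x',t))$, the pair $(y(t),t)$ is good.

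Continue $H$ to smaller values of $t$ by solving $\p_tH=-\p_t\Theta/\p_{y_n}\Theta$, for as long as the pair stays good. Let $d_0(x')\ge0$ be the infimum of the values of $t$ that are reached. By \eqref{theta}, $|\p_tH|\le C\delta$ along the way.

Suppose that $t=d_0(x')>0$. Then $(y(t),t)$ is still good. Apply Lemma \ref{improve} in $B(y(4t),32t)$. Since $\Theta(y(4t),4t)=0$, the number $c$ in that lemma satisfies $|c|\le C\eta$. Also $|y(t)-y(4t)|\le C\delta t$. Therefore $u$ is $C(\eta+\delta)^{1/2}$-flat in $B(y(t),8t)$.

We choose $\eta$, and then $\delta$, so that this number is at most $\eta_0/2$. Flatness is then not the reason why we stopped, so
\begin{equation}\label{stop}
\fint_{B(y(t),8t)}e=\delta^2\qquad\text{when }t=d_0(x')>0.
\end{equation}
In particular $d_0\le CE^{1/n}$.

Set $d(x')=\sup_{z'}\big(d_0(z')-|x'-z'|\big)_+$. This function is $1$-Lipschitz, and $d\ge d_0$. By Vitali's lemma, there are disjoint balls $B'(z_i,8d_i)$, with $d_i=d_0(z_i)$, such that each $B'(z',8d_0(z'))$ meets one of them with $d_0(z')\le2d_i$. The region $\{0<t<d(x')\}$ is covered by the cylinders $B'(z_i,26d_i)\times(0,2d_i)$. The corresponding balls in \eqref{stop} are disjoint, and so
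\begin{equation}\label{d}
\int_{B'_8}d\le C\sum_id_i^n\le CE .
\end{equation}

\medskip\noindent\emph{Step 2: the graph.}
The function $H$ is smooth on $\{t>d(x')\}$. By \eqref{theta}, $|\nabla H|^2\le C\fint_{B^*}e\le C\delta^2$ there. So
\[
G_0(x',t)=H\big(x',\max(t,d(x'))\big)
\]
is $C\delta$-Lipschitz on $B'_8\times[0,6]$. Write $g=G_0(\cdot,0)$.

If a point $p$ lies in $B^*((x',H(x',t)),t)$ with $t>d(x')$, then $|p'-x'|<t$ and $t/2<p_n-g(p')<4t$. For fixed $p$, the integral of $t^{-n}$ over these $(x',t)$ is bounded. By Fubini's theorem and \eqref{d},
\[
\int_{B'_8\times(0,6)}|\nabla G_0|^2\le CE .
\]
Since $G_0$ is Lipschitz and $G_0(\cdot,6)\to0$, it follows that $\sup|G_0|\to0$ as $\gamma\to0$.

Now apply \eqref{two} for all $t\in(d(x'),6]$. On the vertical line over $x'$, the sets $U$ and $\{x_n>g\}$ agree in $B_3$, except where $|x_n-g(x')|\le2d(x')$. By \eqref{d}, their symmetric difference has measure at most $CE$.

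\medskip\noindent\emph{Step 3: smoothing.}
For $x\in Q$ set $G(x)=\int G_0\big(x+\frac{x_n}2\xi\big)\phi(\xi)\,d\xi$. Then $G(\cdot,0)=g$ and
\[
x_n^{i-1}|D^iG(x)|\le C_i\fint_{B(x,x_n/2)}|\nabla G_0|,\qquad i\ge1 .
\]
If $\delta$ was chosen small compared with $\delta_1$, this gives all the statements about $G$.

Finally $D^ku-D^kP_G=\chi_U(D^ku-A)-\chi_{D_G}(D^kP_G-A)+(\chi_U-\chi_{D_G})A$. By \eqref{model}, the square of its $L^2(B_3)$ norm is at most $CE$. Since $u-P_G$ vanishes on $B_3\cap\{x_n<-1\}$, Poincar\'e's inequality completes the proof of \eqref{graph}.
\end{proof}

\section{Limits of flat almost minimizers}

Let $B_r^+=B_r\cap\{x_n>0\}$. For a scalar function $S$ set
\[
\mathcal LS=-\frac{a\,x_n^{k-1}}{(k-1)!}\,S .
\]
This is the derivative of $P_{\e S}$ at $\e=0$, and $|D^k\mathcal LS|\le CN[S]$. Let $\mathcal T$ be the space of functions
\[
\mathcal L\varphi+\psi,\qquad\varphi\in C_c^\infty(B_1),\quad\psi\in C_c^\infty(B_1^+;\R^m).
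\]
We say that $v\in H^k(B_1^+;\R^m)$ solves the \emph{linearized problem} if $\zeta v$ lies in the $H^k(B_1^+)$-closure of $\mathcal T$ for each $\zeta\in C_c^\infty(B_1)$, and
\begin{equation}\label{weak}
\int_{B_1^+}\langle D^kv,D^k\xi\rangle=0\qquad\text{for all }\xi\in\mathcal T.
\end{equation}

\begin{lemma}\label{linear}
Such a $v$ is smooth up to $\{x_n=0\}$, and $\|v\|_{C^{k+1}(B^+_{1/2})}\le C\|v\|_{H^k(B_1^+)}$. Moreover $\langle A,D^kv(0)\rangle=0$, and there are $b\in\R^m$ and $p\perp e_n$ such that
\begin{equation}\label{tang}
D^kv(0)=\frac d{dt}\Big|_{t=0}(a+tb)\otimes(e_n+tp)^{\otimes k}.
\end{equation}
\end{lemma}

\begin{proof}
The boundary conditions are preserved by horizontal translations and by multiplication by smooth functions. So we may test \eqref{weak} with $\Delta_{-h}(\zeta^{2k}\Delta_hv)$, where $\Delta_h$ is a horizontal difference quotient. Since $W$ is positive definite, all horizontal derivatives of $v$ lie locally in $H^k$ up to the flat boundary, with estimates.

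In $B_1^+$, $v$ solves a system of order $2k$ with constant coefficients, in which the coefficient of $\p_n^{2k}$ is invertible. As usual (see \cite[Section 9]{Ag}), the system then controls the normal derivatives of every order. This proves the first statement.

On $\{x_n=0\}$ we have $\p_n^iv=0$ for $i\le k-2$, and $\p_n^{k-1}v=s(x')a$ for some scalar function $s$. Indeed these conditions hold in $\mathcal T$ and pass to $H^k$ limits. This gives \eqref{tang}, with $b=\p_n^kv(0)$ and $p=\nabla's(0)$.

Finally take $\xi=\mathcal L\varphi$ in \eqref{weak} and integrate by parts $k$ times. Only the first integration produces a boundary term, which is $\int_{\{x_n=0\}}\langle D^kv,A\rangle\varphi$. So $\langle D^kv,A\rangle=0$ on the boundary.
\end{proof}

\begin{proposition}\label{strong}
Let $u_j$ be $\sigma_j$-minimizers for $W_j$ in $B_{100}$. Let $P_j$ be half-space solutions for $W_j$ with normal $e_n$, and denote by $A_j$ and $e^j$ the corresponding tensors and excess densities. Suppose that $W_j\to W$, $P_j\to P$, and
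\[
\|u_j-P_j\|_{H^k(B_{100})}\to0,\qquad0<\e_j^2:=\int_{B_{100}}e^j\to0,\qquad\sigma_j=o(\e_j^2).
\]
Then, along a subsequence,
\[
f_j:=\e_j^{-1}\chi_{U(u_j)}(D^ku_j-A_j)\longrightarrow\chi_{\{x_n>0\}}D^kv\quad\text{strongly in }L^2(B_1),
\]
where $v$ solves the linearized problem and $\|v\|_{H^k(B_1^+)}\le C$.
\end{proposition}

\begin{proof}
Let $G_j$ be given by Proposition \ref{approx}, with a small constant $\delta_1$. We write $U_j=U(u_j)$ and $D_j=D_{G_j}$, and denote by $P_{j,G}$ the deformation of $P_j$ by $G$.

A vertical translation of $u_j$ changes $G_j$ by a constant. Translations that tend to $0$ do not affect the conclusion, provided that we prove it in a ball larger than $B_1$. So we may assume that $G_j$ has mean zero, and work in $B_2$.

\medskip\noindent\emph{Step 1: weak limits.}
Set
\[
S_j=G_j/\e_j,\qquad w_j=(u_j-P_{j,G_j})/\e_j .
\]
By Proposition \ref{approx} we may assume that
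\begin{itemize}
\item $S_j\to S$ in $L^2(Q)$ and in $C^k_\loc(Q)$, with $\|S\|_*^2:=\int_{B_2^+}S^2+N[S]^2\le C$;
\item $w_j\to w$ weakly in $H^k(B_2)$ and strongly in $H^{k-1}(B_2)$, with $w=0$ for $x_n<0$;
\item the measures
\[
\Big(\e_j^{-2}\big(e^j+\chi_{U_j\triangle D_j}\big)+|D^kw_j|^2+\chi_{\{x_n>0\}}N[S_j]^2\Big)dx
\]
converge weakly to a finite measure $\mu$ on $B_2$.
\end{itemize}
Splitting the integral at a small value of $x_n$, we also see that
\begin{equation}\label{low}
x_nN[S_j-S]\to0\quad\text{in }L^2(B_2^+).
\end{equation}

Set $v=\mathcal LS+w$, so that $\|v\|_{H^k(B_2^+)}\le C$. On a compact subset of $B_2^+$ we eventually have $\chi_{U_j}=1$, and $(P_{j,G_j}-P_j)/\e_j\to\mathcal LS$ in $C^k$. On a compact subset of $\{x_n<0\}$ we eventually have $\chi_{U_j}=0$. Hence
\begin{equation}\label{wk}
f_j\to\chi_{\{x_n>0\}}D^kv\quad\text{weakly in }L^2(B_2).
\end{equation}

For small $\lambda>0$ set $S^\lambda=S(\cdot+\lambda e_n)$ and $w^\lambda=w(\cdot-\lambda e_n)$. Then $S^\lambda$ is smooth across $\{x_n=0\}$, and $w^\lambda=0$ for $x_n<\lambda$. As $\lambda\to0$ we have $w^\lambda\to w$ in $H^k_\loc$. We also have $\|S^\lambda-S\|_*\to0$, because the weights $x_n^{i-1}$ are nondecreasing. In particular $\zeta v$ lies in the closure of $\mathcal T$ for $\zeta\in C_c^\infty(B_1)$.

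Choose $r\in(1,3/2)$ with $\mu(\p B_r)=0$. We shall prove that
\begin{equation}\label{upper}
\limsup_j\e_j^{-2}\int_{B_r}e^j\le\int_{B_r^+}W\big(D^k(v+\xi)\big)\qquad\text{for all }\xi\in\mathcal T.
\end{equation}
This is enough. With $\xi=0$, \eqref{wk} and \eqref{upper} give the strong convergence in $B_r$. Then \eqref{upper} says that $v$ is a minimizer, which gives \eqref{weak}.

\medskip\noindent\emph{Step 2: the competitor.}
Let $\xi=\mathcal L\varphi+\psi$, and set
\[
\tilde S=S^\lambda+\varphi,\qquad\tilde w=w^\lambda+\psi .
\]
Take $s>0$ so small that $\mathcal A=\overline B_{r+5s}\setminus B_{r-s}$ lies in $B_2\setminus \overline B_1$. Choose cutoffs $\zeta_1,\zeta_2$ with $|D^l\zeta_i|\le Cs^{-l}$ and
\[
\zeta_1=1\text{ on }B_{r+s},\quad\supp\zeta_1\subset B_{r+2s},\qquad
\zeta_2=1\text{ on }B_{r+3s},\quad\supp\zeta_2\subset B_{r+4s}.
\]
Define
\[
G'_j=\e_j\big(\zeta_1\tilde S+(1-\zeta_1)S_j\big),\qquad
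u'_j=P_{j,G'_j}+\e_j\big(\zeta_2\tilde w+(1-\zeta_2)w_j\big).
\]

Let us check that this makes sense for $j$ large. Where $x_n\le s$, Leibniz's rule gives $N[G'_j]\le C\delta_1+o(1)$, with $C$ independent of $s$. On $B_2\cap\{x_n\ge s\}$ we have $N[G'_j]\to0$. So $N[G'_j]\le\delta_*$ if $\delta_1$ is small. Also $G'_j\to0$ uniformly.

Write $D'_j=D_{G'_j}$. For $j$ large we have $P_{j,G'_j}=P_{j,G_j}$ and $D'_j=D_j$ outside $B_{r+3s}$. Therefore $u'_j=u_j$ outside $B_{r+4s}$. The function $\tilde w$ is supported in $D'_j$, and $w_j$ vanishes outside $U_j\cup D_j$. So $u'_j$ vanishes outside
\[
T_j=D'_j\cup\big(U_j\setminus B_{r+3s}\big),\qquad\text{and}\qquad T_j\setminus D'_j\subset U_j\setminus D_j .
\]
By \eqref{exc} and because $\sigma_j=o(\e_j^2)$,
\begin{equation}\label{comp}
\e_j^{-2}\int_{B_r}e^j\le\e_j^{-2}\int_{B_{r+4s}\cap T_j}W_j(D^ku'_j-A_j)+o(1).
\end{equation}

\medskip\noindent\emph{Step 3: its excess.}
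In $B_r$ we have $u'_j=P_{j,\e_j\tilde S}+\e_j\tilde w$ and $T_j=D'_j$. Since $\tilde S$ is smooth up to the boundary, the part of the integral in \eqref{comp} that comes from $B_r$ converges to
\[
\int_{B_r^+}W\big(D^k(\mathcal L\tilde S+\tilde w)\big).
\]
By \eqref{model}, the rest is at most
\[
C\int_{\mathcal A}\Big(\chi_{\{x_n>0\}}N[G'_j/\e_j]^2+\e_j^{-2}\chi_{U_j\setminus D_j}+\big|D^k\big(\zeta_2\tilde w+(1-\zeta_2)w_j\big)\big|^2\Big).
\]
On $\mathcal A$ we have $\tilde S=S^\lambda$ and $\tilde w=w^\lambda$. The terms of $N[G_j'/\e_j]$ in which a derivative falls on $\zeta_1$ are bounded by $C_s\big(|S^\lambda-S_j|+x_nN[S^\lambda-S_j]\big)$. The terms in which a derivative falls on $\zeta_2$ only involve derivatives of $w^\lambda-w_j$ of order less than $k$. By \eqref{low}, the upper limit of the last display is at most
\[
C\mu(\mathcal A)+C\int_{\mathcal A\cap B_2^+}\big(N[S^\lambda]^2+|D^kw^\lambda|^2\big)
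+C_s\big(\|S^\lambda-S\|_*^2+\|w^\lambda-w\|^2_{H^{k-1}(\mathcal A)}\big).
\]
Here $C$ does not depend on $s$, and $C_s$ does not depend on $\lambda$. Let $\lambda\to0$, and then $s\to0$. Since $\mu(\p B_r)=0$, we obtain \eqref{upper}.
\end{proof}

\section{Flat free boundaries are $C^{1,\beta}$}

\begin{theorem}\label{main}
There are $\e_0>0$, depending only on $n,m,k,\Lambda,\alpha$, and $r_0>0$, depending also on $\kappa$ and the H\"older constants of $W$ and $q$, with the following property. Let $u$ be an almost minimizer in $\Omega$, let $x\in\Gamma$, and let $B(x,r)\Subset\Omega$ with $r\le r_0$. Suppose that
\[
\|u_{x,r}-P\|_{H^k(B_1)}\le\e_0
\]
for some half-space solution $P$ for $W_x$. Then every point of $\Gamma\cap B(x,r/4)$ is regular.
\end{theorem}

We start with one step of the iteration. Denote by $E(y,\rho,P)$ the average over $B(y,\rho)$ of the excess density with respect to $P$.

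\begin{lemma}\label{decay}
There are $\theta\in(0,1/4)$, $\gamma>0$ and $C_1$ with the following property. Let $u$ be a $\sigma$-minimizer for $W$ in $B_1$, with $\sigma\le\gamma$ and $0\in\Gamma$. Suppose that $u$ is $\eta_0$-flat in $B_1$ with respect to $P$, and that $E(0,1,P)\le\gamma$. Then $u$ is $\eta_0$-flat in $B_\theta$ with respect to a half-space solution $P'$ for $W$ such that
\[
E(0,\theta,P')\le\theta E(0,1,P)+C_1\sigma .
\]
\end{lemma}

\begin{proof}
Fix a small $\theta$, and suppose that $(u_j,W_j,P_j,\sigma_j)$ is a counterexample with $\gamma=1/j$ and $C_1=j$. Write $E_j=E(0,1,P_j)$. After rotations, we may assume that the $P_j$ have normal $e_n$, and that $W_j\to W$ and $P_j\to P$.

By Lemma \ref{improve}, $u_j\to P$ in $H^k(B_{1/2})$. So the flatness required in $B_\theta$ holds, for $j$ large, with respect to any sequence $P'_j\to P$. Taking $P'_j=P_j$, we see that $\theta^{-n}E_j>j\sigma_j$. The same choice shows that the excess in $B_{1/2}$ is at least $\theta^{n+1}E_j$. Hence Proposition \ref{strong} applies to the functions $(u_j)_{0,1/200}$, with $\e_j^2\le CE_j$.

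Let $v$ be the limit, let $b$ and $p$ be as in Lemma \ref{linear}, and write $A_j=a_j\otimes e_n^{\otimes k}$. Then
\[
(a_j+\e_jb)\otimes(e_n+\e_jp)^{\otimes k}=A_j+\e_jD^kv(0)+o(\e_j).
\]
Since $\langle A,D^kv(0)\rangle=0$, the value of $W_j$ on this tensor is $1+o(\e_j)$. After normalizing, we get a half-space solution $P'_j$ for $W_j$, with normal close to $e_n$, whose tensor is $A_j+\e_jD^kv(0)+o(\e_j)$. By the strong convergence and Lemma \ref{linear},
\[
\lim_j\e_j^{-2}E(0,\theta,P'_j)=\fint_{B_{200\theta}}\chi_{\{x_n>0\}}W\big(D^kv-D^kv(0)\big)\le C\theta^2 .
\]
Thus $E(0,\theta,P'_j)\le C\theta^2E_j$ for $j$ large, with $C$ independent of $\theta$. This is a contradiction if $\theta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $y\in\Gamma\cap B(x,r/3)$. By \eqref{strip}, $|(y-x)\cdot\nu|/r$ is as small as we want when $\e_0$ and $r_0$ are small. Multiplying $P$ by a factor close to $1$, we get a half-space solution $P_0$ for $W_y$. Then $u$ is $\eta_0$-flat in $B(y,r/2)$ with respect to $P_0$, and $E(y,r/2,P_0)$ is as small as we want.

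Set $\rho_i=\theta^ir/2$, and apply Lemma \ref{decay} repeatedly, with the form $W_y$ and $\sigma=C_*\rho_i^\alpha$. We obtain half-space solutions $P_i$ such that $u$ is $\eta_0$-flat in $B(y,\rho_i)$ with respect to $P_i$, and
\begin{equation}\label{iter}
E(y,\rho_i,P_i)\le\gamma'\theta^{2\beta i}.
\end{equation}
Here $\gamma'\le\gamma$ is as small as we want.

By \eqref{strip}, $U$ fills a fixed proportion of each $B(y,\rho_i)$. So the tensors satisfy $|A_{i+1}-A_i|\le C\sqrt{\gamma'}\theta^{\beta i}$. A tensor determines its normal up to sign, and \eqref{strip} fixes the sign. Hence the $P_i$ converge to a half-space solution for $W_y$, with tensor $A(y)$ and normal $\nu(y)$. For $\rho\le r/2$,
\begin{equation}\label{camp}
\fint_{B(y,\rho)}\chi_U|D^ku-A(y)|^2\le C(\rho/r)^{2\beta}.
\end{equation}
Comparing two nearby points $y,y'\in\Gamma$ at the scale $|y-y'|$, we get in the same way
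\[
|A(y)-A(y')|+|\nu(y)-\nu(y')|\le C(|y-y'|/r)^\beta .
\]

By \eqref{iter}, Lemma \ref{improve} and \eqref{strip}, there is $\tau(\rho)\to0$, independent of $y$, such that in $B(y,\rho)$
\[
\{p:(p-y)\cdot\nu(y)>\tau(\rho)\rho\}\subset U\subset\{p:(p-y)\cdot\nu(y)>-\tau(\rho)\rho\}.
\]
Since $\nu$ is continuous, near each of its points $\Gamma$ meets every short segment in the normal direction exactly once, and $U$ lies on one side. The resulting graph is differentiable, with normal $\nu$. So it is $C^{1,\beta}$.

Finally let $p\in U$ be close to $\Gamma\cap B(x,r/4)$. Set $d=\dist(p,\Gamma)$, and let $y$ be a nearest point of $\Gamma$. By \eqref{camp},
\[
\osc(p,d)+|M(p,d)-A(y)|\le C(d/r)^\beta.
\]
For $\rho\le d$ we have $z(p,\rho)=0$, by \eqref{null}. Iterating \eqref{osc} gives $\osc(p,\rho)\le C\rho^\beta$, with $C$ independent of $p$. By Campanato's criterion, $D^ku$ is $C^{0,\beta}$ up to $\Gamma$. Its boundary value $A(y)$ satisfies $W_y(A(y))=1$, which is the required condition.
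\end{proof}

The next criterion involves only the set $U$.

\begin{theorem}\label{tangent}
Let $u$ be an almost minimizer. A point $x\in\Gamma$ is regular if and only if there are $r_j\to0$ such that $r_j^{-1}(U-x)$ converges locally in measure to a half-space.
\end{theorem}

\begin{proof}
One direction is clear. For the other, let $v$ be a blow-up limit along a subsequence of $r_j$. By Lemma \ref{compact} we may assume that $U(v)=\{x_n>0\}$. So $v$ solves the Euler--Lagrange system in the half-space, with zero Dirichlet data. The boundary estimates for this problem give
\[
\sup_{B_R^+}|D^{k+1}v|\le CR^{-1}\|D^kv\|_\infty .
\]
Letting $R\to\infty$, we get $v=a(x_n)_+^k/k!$ with $a\ne0$.

Set $A=a\otimes e_n^{\otimes k}$. For $\varphi\in C_c^\infty(B_1)$ let $v_t=a(x_n+t\varphi)_+^k/k!$. The motion of the boundary contributes $(W_x(A)+1)\int\varphi$ to the derivative of the energy, and the change of $D^kv$ contributes $-2W_x(A)\int\varphi$. Thus
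\begin{equation}\label{var}
\frac d{dt}\Big|_{t=0}J_{B_1}^{W_x}(v_t)=\big(1-W_x(A)\big)\int_{\{x_n=0\}}\varphi .
\end{equation}
Since $v$ is a minimizer, $W_x(A)=1$. The convergence to $v$ is strong in $H^k_\loc$, so Theorem \ref{main} applies.
\end{proof}

In particular, the set where $U$ has a measure-theoretic normal is relatively open in $\Gamma$, and is a $C^{1,\beta}$ hypersurface. By Theorem \ref{lip} and Lemma \ref{nondeg}, $U$ has positive lower density at each point of $\Gamma$. So wherever $U$ has locally finite perimeter, $\mathcal H^{n-1}$-almost every point of $\Gamma$ is regular or is a point of density $1$ for $U$.

\section{Elasticity and plates: regularity almost everywhere for harmonic measure}

We say that $x\in\Gamma$ is a \emph{one-phase point} if $U(v)$ is connected and different from $\R^n$ for every blow-up limit $v$ at $x$. Otherwise we call $x$ a \emph{two-phase point}.

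In case (L) set $h=(\dv u,\curl u)$, and in case (B) set $h=\Delta u$. We use two features of these examples. If $u$ solves the Euler--Lagrange system in an open set, then $h$ is harmonic there. If in addition $h$ is constant, then all the components of $D^ku$ are harmonic.

\begin{theorem}\label{harm}
Let $u$ be an almost minimizer in case {\rm(L)} or {\rm(B)}. Suppose that $\Delta h$, computed in $U$, is bounded on $U\cap B$ for each ball $B\Subset\Omega$; this is automatic when $\kappa=0$. Then the set of singular one-phase points has zero harmonic measure in every component of $U\cap B$, for every ball $B\Subset\Omega$.
\end{theorem}

We blow up $u$ together with a Green function, as is customary for harmonic measure (see \cite{KPT}). We do this twice: first to make $h$ constant, and then to make $D^ku$ constant.

Let $\mathcal F$ be the set of continuous functions on $\overline B_1$ that coincide with $a(x\cdot\nu)^k/k!$ on $B_1\cap\{x\cdot\nu>0\}$, for some unit vector $\nu$ and some $a$ with $|a|\ge\Lambda^{-3/2}$. Nothing is required on the other half of the ball. This set is closed under uniform convergence. We say that a point $x$ is \emph{$\eta$-bad for $u$ below the scale $r_1$} if
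\[
z(x,r)\ge\eta\quad\text{and}\quad\dist_{L^\infty(B_1)}(u_{x,r},\mathcal F)\ge\eta\qquad\text{for all }r<r_1 .
\]
These conditions are closed, and they pass to blow-up limits by Lemma \ref{compact}.

\begin{lemma}\label{blow}
Let $u$ be an almost minimizer, let $B\Subset\Omega$ be a ball, and let $V$ be a component of $U\cap B$, with harmonic measure $\omega$. Let $X$ be the set of points of $B\cap\p V$ that are $\eta$-bad below the scale $r_1$, and suppose that $\omega(X)>0$. Let $T$ be a linear map such that $f=T(D^ku)$ has a bounded Laplacian in $V$.

Then there are a blow-up limit $v$ of $u$ and a component $V'\neq B_3$ of $U(v)\cap B_3$ such that $T(D^kv)$ is constant on $V'$, and each point of $B_3\cap\p V'$ is $\eta$-bad for $v$ at all scales.
\end{lemma}

\begin{proof}
Let $g$ be the Green function of $V$ with the same pole as $\omega$, extended by zero. Away from the pole, $g$ agrees almost everywhere with a subharmonic function, and $\Delta g=\omega$.

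Write $f=f_0+f_1$, where $f_1\in C^1(\R^n)$ is the Newtonian potential of $\chi_V\Delta f$. By Theorem \ref{lip}, $f_0$ is a bounded harmonic function in $V$. The Riesz decomposition of $|f_0|^2$ shows that $\int_Vg|\nabla f_0|^2<\infty$. So $\mu=\chi_Vg|\nabla f|^2dx$ is a finite measure, which does not charge $\p V$.

By the differentiation theorem for Radon measures, we can choose $x\in X$ such that, as $r\to0$,
\begin{equation}\label{dens}
\mu(B(x,r))+\omega(B(x,r)\setminus X)=o\big(\omega(B(x,r))\big),\qquad\liminf r^{-n}\omega(B(x,r))>0 .
\end{equation}
Set $s(r)=\sup_{B(x,r)}g$. Since $\omega(B(x,r/2))\le Cr^{n-2}s(r)$, we have $s(r)\ge cr^2$ for $r$ small. Hence there are $r_j\to0$ with $s(8r_j)\le8^3s(r_j)$.

The functions $g_j=g(x+r_j\cdot)/s(r_j)$ are subharmonic and uniformly bounded in $B_8$, with $\sup_{B_1}g_j=1$. We may assume that $g_j\to g_\infty$ in $L^1_\loc(B_8)$, and that $u_j=u_{x,r_j}$ converges to a blow-up limit $v$. By the mean value inequality, $g_\infty\not\equiv0$ in $B_2$. By Lemma \ref{compact}, $g_\infty=0$ on $\operatorname{int}Z(v)$.

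The measures $\Delta g_j$ have bounded mass in $B_4$. By \eqref{dens}, each point of $B_3\cap\supp\Delta g_\infty$ is therefore a limit of points of $r_j^{-1}(X-x)$. So it is $\eta$-bad for $v$ at all scales. In particular it does not lie in $U(v)$, and $g_\infty$ is harmonic in $U(v)\cap B_3$.

By \eqref{null}, $g_\infty>0$ on some component $V'$ of $U(v)\cap B_3$. Since $0$ is $\eta$-bad for $v$, we have $V'\ne B_3$. Every neighborhood of a point of $B_3\cap\p V'$ meets both $V'$ and $\operatorname{int}Z(v)$. So $g_\infty$ is not harmonic near that point, which is therefore $\eta$-bad.

Finally choose a closed ball $K\subset V'$ on which $v\ne0$. For $j$ large, a fixed connected neighborhood of $K$ lies in $U(u_j)$, and $g_j$ is harmonic there. So $g_j\ge c>0$ on $K$, and $x+r_jK\subset V$. By \eqref{dens},
\[
c\int_K|\nabla T(D^ku_j)|^2\le\frac{\mu(B(x,4r_j))}{r_j^{n-2}s(r_j)}\longrightarrow0 .
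\]
Thus $T(D^kv)$ is constant on $K$, and hence on $V'$ by analyticity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{harm}]
Let $x$ be a one-phase point. Then $\liminf_{r\to0}z(x,r)>0$. Otherwise, by shrinking the radii slowly, we would find a blow-up limit with $|Z(v)|=0$, that is, with $U(v)=\R^n$.

Suppose that some blow-up limit $v$ at $x$ belongs to $\mathcal F$. Since $U(v)$ is connected and $v$ is analytic there, $v=a(y\cdot\nu)^k/k!$ on $U(v)$. So $\Gamma(v)\subset\nu^\perp$, and $U(v)$ is a half-space. By Theorem \ref{tangent}, $x$ is regular.

Thus each singular one-phase point is $\eta$-bad below the scale $r_1$, for some rational $\eta$ and $r_1$. It is enough to show that the set $X$ of Lemma \ref{blow} has zero harmonic measure.

Suppose not, and apply the lemma with $f=h$. We get a minimizer $v$ and a component $V'$ on which $D^kv$ is harmonic. The set $B_3\cap\p V'$ has positive harmonic measure in $V'$. Otherwise the Green function of $V'$ would be harmonic in $B_3$ away from its pole, while vanishing on the nonempty open set $B_3\cap\operatorname{int}Z(v)$.

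So we can apply the lemma again, to $v$ and $V'$, with $T$ the identity. We get a minimizer $\tilde v$ for a constant form $W$, and a component $V''\ne B_3$ on which $D^k\tilde v$ is constant. Every point of $B_3\cap\p V''$ is $\eta$-bad for $\tilde v$.

Pick such a point $y$. On $V''$, the function $\tilde v$ coincides with a nonzero polynomial $R$, homogeneous of degree $k$ about $y$. The set $B_3\cap\p V''$ lies in the affine subspace $\{D^{k-1}R=0\}$. It separates $V''$ from $\operatorname{int}Z(\tilde v)$ in $B_3$, so this subspace is a hyperplane. Hence
\[
R(x)=a\big((x-y)\cdot\nu\big)^k/k!\qquad\text{and}\qquad V''=B_3\cap\{(x-y)\cdot\nu>0\}.
\]

Now vary $\tilde v$ in $V''$ only, as in \eqref{var}, with $\varphi\le0$. This shrinks $V''$, and does not interfere with the rest of the support. Minimality gives $W(a\otimes\nu^{\otimes k})\ge1$, so $|a|\ge\Lambda^{-3/2}$. Then $\tilde v_{y,r}\in\mathcal F$ for $r$ small, which is impossible because $y$ is $\eta$-bad.
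\end{proof}

\noindent{\bf Remark.} Suppose that $U$ is locally a nontangentially accessible domain. The exterior corkscrews and the Harnack chains pass to blow-up limits, so all points of $\Gamma$ are one-phase points. In the setting of Theorem \ref{harm}, the regular points then form a dense open subset of $\Gamma$, of full harmonic measure. For instance, the free boundary cannot be a snowflake.

\section{Systems near the Laplacian}

Let $n^*$ be the first dimension in which the one-phase problem of \cite{AC} has a singular minimizing cone. It is known that $5\le n^*\le7$ \cite{JS,DJ}, and $n^*=7$ according to \cite{O}.

We use the following theorem from \cite{MTV}. If $v$ is a vector-valued minimizer of $\int|\nabla v|^2+q^2\chi_{\{v\ne0\}}$ with $q$ constant, then $\{v\neq0\}$ has locally finite perimeter. Its boundary consists of a smooth part, a set of points where $\{v\ne0\}$ has density $1$, and a set of dimension at most $n-n^*$, which is empty if $n<n^*$.

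\begin{theorem}\label{near}
Let $k=1$, $\eta\in(0,1/4]$ and $s>\max(0,n-n^*)$. There is $\delta>0$ such that the following holds for every almost minimizer, provided that $\big|W(x,\xi)-|\xi|^2\big|\le\delta|\xi|^2$ for all $x$ and $\xi$.
\begin{enumerate}
\item The regular points are dense in $\Gamma$.
\item The set of singular points with $\liminf_{r\to0}z(x,r)>\eta$ has zero $\mathcal H^s$ measure. It is empty if $n<n^*$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a compact set $K\subset\Omega$ and a small $r_1$. Let $\Sigma$ be the set of $x\in\Gamma\cap K$ such that $z(x,r)\ge\eta$ for all $r<r_1$, and let $\Sigma'$ be its singular part.

Iterating \eqref{osc} gives $\osc(x,r)\le C$ for all $x\in K$, once $r$ is small enough (depending on $u$). Since $z^{1/2}|M|\le\osc$, the functions $u_{x,r}$ with $x\in\Sigma$ are then bounded in $H^1(B_4)$, by a constant that does not depend on $u$.

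We claim that for $\delta$ small, for $r$ small enough (depending on $u$), and for all $x\in\Sigma$:
\begin{itemize}
\item $B(x,r)$ contains a regular point;
\item $\Sigma'\cap B(x,r)$ is empty if $n<n^*$, and in any case can be covered by balls centered on $\Sigma'$ whose radii satisfy $\sum\rho_i^s\le r^s/2$.
\end{itemize}

Otherwise, take counterexamples with $\delta\to0$, and with radii so small that the rescaled constants $\kappa$ and the rescaled H\"older constants tend to $0$. The rescaled functions $u_j$ converge to a minimizer $v$ of the problem in \cite{MTV}.

Both $U(v)$ and $Z(v)$ have positive measure in $B_1$. So the reduced boundary of $U(v)$ meets $B_1$, and $v$ has regular points there by Theorem \ref{tangent}. Near a regular point of $v$ and for $j$ large, $\Gamma(u_j)$ is nonempty, and is regular by Theorem \ref{main}. This gives the first assertion.

It also shows that the limits of points of the rescaled sets $\Sigma'$ are singular points of $v$. At these limits $Z(v)$ has lower density at least $\eta$. So they form a compact set of zero $\mathcal H^s$ measure, which is empty if $n<n^*$. A finite cover of this set by open balls with $\sum(2\rho_i)^s\le1/2$ gives the second assertion for $j$ large. This contradiction proves the claim.

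Iterating the covering gives $\mathcal H^s(\Sigma')=0$, and the second statement follows. For the first one, notice that each ball centered on $\Gamma$ contains a point where a ball contained in $Z$ touches $\Gamma$. At that point $z\ge1/4$ at all small scales, so the claim applies.
\end{proof}

\section{Plates of least buckling load}

P\'olya and Szeg\H{o} conjectured that the disk has the least buckling load among clamped plates of given area. In any dimension, the problem is to minimize
\begin{equation}\label{buck}
|\{u\ne0\}|^{2/n}\,\frac{\int|\Delta u|^2}{\int|\nabla u|^2}\qquad\text{among }u\in H^2(\R^n)\setminus\{0\}.
\end{equation}
The known arguments that identify the optimal set assume that its boundary is smooth and connected \cite{AB,SW}. The next result gives partial regularity in all dimensions; for $n=2$, more is proved in \cite{LN}.

\begin{corollary}
Let $u$ minimize \eqref{buck}. Then $\Gamma(u)$ is a $C^{1,1/4}$ hypersurface near each point where $U(u)$ has a half-space as a weak tangent. Almost every point of $\Gamma(u)$ for harmonic measure is regular or two-phase.
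\end{corollary}

\begin{proof}
Write
\[
R=\int|D^2u|^2=\int|\Delta u|^2,\qquad \ell=\frac{R}{\int|\nabla u|^2},\qquad q^2=\frac{2R}{n|\{u\ne0\}|}.
\]
Let $B$ be a ball of small radius $r$, and let $v\in u+H^2_0(B)$. Set $I=\int_B(1+|D^2u|^2)$ and $t=|\{v\ne0\}|-|\{u\ne0\}|$. To check \eqref{am}, we may assume that $\int_B|D^2v|^2\le CI$. Then
\[
\int|\nabla v|^2-\int|\nabla u|^2\ge-2\int(v-u)\Delta u\ge-Cr^2I .
\]
By minimality and the convexity of $\tau\mapsto\tau^{-2/n}$,
\[
\int|D^2v|^2\ge\ell\Big(1+\frac t{|\{u\ne0\}|}\Big)^{-2/n}\int|\nabla v|^2\ge R-q^2t-Cr^2I,
\]
where $C$ depends on $u$. So $u$ is an almost minimizer in case (B), with $\alpha=1$.

By \eqref{null}, variations supported in $U$ do not increase the volume. Hence $\Delta^2u=-\ell\Delta u$ in $U$. The right-hand side is locally bounded by Theorem \ref{lip}, so Theorems \ref{tangent} and \ref{harm} apply.
\end{proof}

\bigskip
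Two questions remain open. We do not describe the free boundary near two-phase points. We also do not know whether $U$ always has locally finite perimeter, since the classical proof of this fact uses the subharmonicity of $|u|$. For a general form $W$, we therefore have no bound on the Hausdorff measure of the singular set.

\begin{thebibliography}{MTV}
\bibitem[Ag]{Ag} S. Agmon, \emph{Lectures on elliptic boundary value problems}, Van Nostrand, 1965.
\bibitem[Al]{Al} F. J. Almgren, Existence and regularity almost everywhere of solutions to elliptic variational problems among surfaces of varying topological type and singularity structure, Ann. of Math. 87 (1968).
\bibitem[AC]{AC} H. W. Alt and L. A. Caffarelli, Existence and regularity for a minimum problem with free boundary, J. Reine Angew. Math. 325 (1981).
\bibitem[AB]{AB} M. S. Ashbaugh and D. Bucur, On the isoperimetric inequality for the buckling of a clamped plate, Z. Angew. Math. Phys. 54 (2003).
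\bibitem[CSY]{CSY} L. A. Caffarelli, H. Shahgholian and K. Yeressian, A minimization problem with free boundary related to a cooperative system, Duke Math. J. 167 (2018).
\bibitem[DET]{DET} G. David, M. Engelstein and T. Toro, Free boundary regularity for almost-minimizers, Adv. Math. 350 (2019).
\bibitem[DT]{DT} G. David and T. Toro, Regularity of almost minimizers with free boundary, Calc. Var. Partial Differential Equations 54 (2015).
\bibitem[DHN]{DHN} G. De Philippis, J. Hirsch and M. Nahon, Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems, arXiv:2609.12180.
\bibitem[DNY]{DNY} A. De Rosa, R. Neumayer and H. Yu, Singular set estimates in quasilinear Alt--Caffarelli problems, arXiv:2610.34986.
\bibitem[De]{De} D. De Silva, Free boundary regularity for a problem with right hand side, Interfaces Free Bound. 13 (2011).
\bibitem[DJ]{DJ} D. De Silva and D. Jerison, A singular energy minimizing free boundary, J. Reine Angew. Math. 635 (2009).
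\bibitem[DS]{DS} D. De Silva and O. Savin, Almost minimizers of the one-phase free boundary problem, Comm. Partial Differential Equations 45 (2020).
\bibitem[DKV]{DKV} S. Dipierro, A. Karakhanyan and E. Valdinoci, A free boundary problem driven by the biharmonic operator, Pure Appl. Anal. 2 (2020).
\bibitem[GM]{GM} H.-C. Grunau and M. M\"uller, Global minimizers for a two-sided biharmonic Alt--Caffarelli problem, arXiv:2601.10297.
\bibitem[JS]{JS} D. Jerison and O. Savin, Some remarks on stability of cones for the one-phase free boundary problem, Geom. Funct. Anal. 25 (2015).
\bibitem[KPT]{KPT} C. Kenig, D. Preiss and T. Toro, Boundary structure and size in terms of interior and exterior harmonic measures in higher dimensions, J. Amer. Math. Soc. 22 (2009).
\bibitem[KL]{KL} D. Kriventsov and F. Lin, Regularity for shape optimizers: the nondegenerate case, Comm. Pure Appl. Math. 71 (2018).
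\bibitem[LN]{LN} J. Lamboley and M. Nahon, Boundary regularity of a fourth order Alt--Caffarelli problem and applications to the minimization of the critical buckling load, preprint.
\bibitem[Lu]{Lu} S. Luckhaus, Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold, Indiana Univ. Math. J. 37 (1988).
\bibitem[MTV]{MTV} D. Mazzoleni, S. Terracini and B. Velichkov, Regularity of the free boundary for the vectorial Bernoulli problem, Anal. PDE 13 (2020).
\bibitem[O]{O} OpenAI, The critical dimension for one-phase Bernoulli minimizers, preprint, 2026, github.com/openai/math.
\bibitem[SW]{SW} K. Stollenwerk and A. Wagner, Optimality conditions for the buckling of a clamped plate, J. Math. Anal. Appl. 432 (2015).
\end{thebibliography}
\end{document}
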